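\documentclass[reqno]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The Burnside problem for birational transformations]{On the Burnside problem for groups of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E07; Secondary 20F50, 37P20}
\keywords{Cremona group, periodic group, $p$-adic dynamical system, lifting of cycles}

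\begin{abstract}
A finitely generated group of birational transformations of an algebraic variety is examined through its reductions modulo $p^2$. In characteristic zero, such a group is shown to be finite whenever all its elements have finite order. This solves the Burnside problem for the complex Cremona groups in every dimension, and we describe their periodic subgroups up to bounded index. In characteristic $p$, finiteness holds exactly when the finite $p$-subgroups have bounded order.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over a field $k$, that is, an integral separated $k$-scheme of finite type. Let $\Bir(X)$ be the group of its birational transformations, identified with the group of $k$-automorphisms of the function field $k(X)$. For $X=\mathbb{P}^n_k$ this is the Cremona group $\Cr_n(k)$. A group is called \emph{periodic} if each of its elements has finite order. The \emph{Burnside problem} for $\Bir(X)$ asks whether its finitely generated periodic subgroups are finite. Background on Cremona groups can be found in \cite{CantatSurvey}, and on the growth of groups in \cite{Harpe}.

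Our main result answers this question in characteristic zero, with no condition on $X$ or on its dimension (see Theorem \ref{thm-zero}).

\medskip
\noindent{\bf Theorem A.} {\em Let $X$ be a variety over a field of characteristic $0$. Then every finitely generated periodic subgroup of $\Bir(X)$ is finite.}
\medskip

For subgroups of $\GL_n(\mathbb{C})$ this is a classical theorem of Schur. For groups of regular automorphisms it follows from the work of Bass and Lubotzky \cite{BL}; see also Bell, Ghioca and Tucker \cite{BGT}. For birational transformations of complex surfaces it is due to Cantat \cite{Cantat}. Urech \cite{Urech} then described all periodic subgroups of $\Cr_2(\mathbb{C})$, and Lonjou, Przytycki and Urech \cite{LPU} treated the plane over an arbitrary field. These three papers rely on the geometry of surfaces.

Less was known in higher dimension. Cornulier \cite{Cornulier} proved that Cremona groups are sofic. Cantat and Xie \cite{CX} showed that a subgroup with Kazhdan's property (T), or with a weaker expansion property, has a finite index subgroup preserving a $p$-adic polydisk, which settles the question for such groups. The results of Prokhorov and Shramov \cite{PS14,PS16} and Birkar \cite{Birkar} control the finite subgroups. They leave room for infinite periodic groups whose finite subgroups have bounded order, such as the free Burnside groups of large odd exponent \cite{Adian}. To our knowledge, the problem was open for $\Cr_n(\mathbb{C})$ for every $n\ge 3$.

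In positive characteristic we obtain a criterion (see Theorem \ref{thm-p}).

\medskip
\noindent{\bf Theorem B.} {\em Let $X$ be a variety over a field of characteristic $p>0$. A finitely generated periodic subgroup of $\Bir(X)$ is finite if and only if the orders of its finite $p$-subgroups are bounded. In particular, it is finite if it has no element of order $p$.}
\medskip

We do not know whether this boundedness is automatic, so the problem in characteristic $p$ is not completely solved here.

Both theorems come from a statement about all finitely generated subgroups. By theorems of Malcev and Selberg, a finitely generated linear group in characteristic $0$ is residually finite and has a torsion-free subgroup of finite index. We do not know whether the same holds in $\Bir(X)$, but a substitute does hold, with a polynomial loss. Given a finite symmetric generating set of a group, write $B(r)$ for the set of products of at most $r$ generators. A group is \emph{residually-$p$} if its homomorphisms to finite $p$-groups separate its elements. The substitute reads as follows (see Theorem \ref{thm-growth}).

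\medskip
\noindent{\bf Theorem C.} {\em Let $\Gamma$ be a finitely generated subgroup of $\Bir(X)$. There are constants $C$ and $D$ such that for every integer $r\ge1$ one can find a prime $p$, a residually-$p$ subgroup $N\subset\Gamma$ and an element $\gamma\in\Gamma$ with
$$
|B(r)\cap\gamma N|\ \ge\ \frac{|B(r)|}{Cr^{D}}.
$$
If $k$ has characteristic $0$, then $N$ is torsion-free. Otherwise $p$ is the characteristic of $k$.}
\medskip

The same construction detects non-amenability (see Theorem \ref{thm-amenable}).

\medskip
\noindent{\bf Theorem D.} {\em Over any field, a non-amenable subgroup of $\Bir(X)$ contains a finitely generated non-amenable subgroup which is residually-$p$ for some prime $p$. In particular, subgroups of finite exponent are amenable.}
\medskip

Together with what is known about finite subgroups, Theorem A gives the structure of periodic subgroups that need not be finitely generated (see Theorems \ref{thm-cremona} and \ref{thm-fg}). The first statement is the analogue of the Jordan--Schur theorem.

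\medskip
\noindent{\bf Theorem E.} {\em For each $n$ there is a constant $J(n)$ such that, over any field $k$ of characteristic $0$, every periodic subgroup of $\Cr_n(k)$ has a subgroup of index at most $J(n)$ which embeds in $(\Q/\Z)^n$.}

\medskip
\noindent{\bf Theorem F.} {\em If $k$ is finitely generated over $\Q$ and $X$ is geometrically irreducible, then every periodic subgroup of $\Bir(X)$ is finite. This applies in particular to $\Cr_n(\Q)$.}
\medskip

Our starting point is the method of Desjardins and Zieve \cite{DZ}, as developed by Fan and Liao \cite{FL} for polynomials on $\Z_p$. The return map along a cycle modulo $p^n$ is replaced by an affine map $t\mapsto b+at$ over $\F_p$. This affine map decides how the cycle lifts, and for odd $p$ and $n\ge2$ a cycle that grows once grows forever. Hence a transformation of finite order whose linearization is trivial must be the identity. We attach the linearization to each point of $X$ modulo $p$, which multiplies the number of points by only a power of $p$. A periodic group acts \emph{freely} on such framed points. Each generator is undefined on a proportion $O(1/p)$ of them, and so a ball of radius comparable to $p$ has at most $p^{O(1)}$ elements. Gromov's theorem on polynomial growth then applies.

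Two further ideas are borrowed. The almost invariance of the points modulo $p$, by the Lang--Weil estimates, is the basis of \cite{Cornulier} and \cite{CX}. The passage from an almost invariant set to a bound on balls is the argument of Coulhon and Saloff-Coste \cite{CSC}. Our contribution is to make the action free at polynomial cost, so that no expansion hypothesis on the group is needed.

Here is the plan. Sections \ref{sec-zero} and \ref{sec-p} study the automorphisms of a local ring with trivial linearization, in characteristic $0$ and in characteristic $p$ respectively. Section \ref{sec-growth} constructs the framed points and proves Theorem C. Theorems A, B and D are deduced in Section \ref{sec-finite}. Section \ref{sec-cremona} is concerned with Theorems E and F.

\section{Induced dynamics on $\cO/\m^2$ (characteristic $0$)}\label{sec-zero}

For a local ring $\cO$ with maximal ideal $\m$, put
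$$
G(\cO):=\ker\bigl(\Aut(\cO)\to\Aut(\cO/\m^2)\bigr).
$$
In this section $p$ is an odd prime, and $\cO$ is a noetherian local ring whose completion is $\Z_p[[x_1,\dots,x_d]]$, with $d\ge1$. The arguments are the $d$-dimensional form of those in \cite[Section 2]{FL}. Corollary \ref{cor-tf} is known in several forms \cite{BL,Bell,Poonen}, and we give the proof for completeness.

An automorphism $\sigma$ of $\cO$ extends continuously to the completion. There it is given by $\sigma(h)=h\circ g$, where $g=(\sigma(x_1),\dots,\sigma(x_d))$. The tuple $g$ defines a $1$-Lipschitz map from the ball $\mathbb{B}:=(p\Z_p)^d$ to itself, and $\sigma^j$ corresponds to the iterate $g^j$. For $t\in\Z_p^d$ we have
$$
g(pt)\equiv p\,\Phi(t) \pmod{p^2},\qquad \Phi(t):=\frac{g(0)}{p}+g'(0)\,t .
$$
We regard $\Phi$ as an affine permutation of $\F_p^d$ and call it the \emph{linearization} of $\sigma$. It records precisely the action of $\sigma$ on
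$$
\cO/\m^2\cong T_p:=\Z_p[[x_1,\dots,x_d]]/(p,x_1,\dots,x_d)^2 .
$$
Thus $G(\cO)$ consists of the automorphisms with trivial linearization. Every automorphism of $T_p$ has the form $x\mapsto pb+ax$ with $a\in\GL_d(\F_p)$ and $b\in\F_p^d$, so
\begin{equation}\label{eq-aut0}
|\Aut(T_p)|\le p^{d^2+d}.
\end{equation}

\begin{lem}\label{lem-lin}
Let $\sigma\in G(\cO)$ and $x\in\mathbb{B}$, and put $a:=g'(x)$.\\
\indent {\rm (i)} We have $g(x)\equiv x\pmod{p^2}$ and $a\equiv I\pmod p$.\\
\indent {\rm (ii)} If $g(x)=x+p^nb$ with $n\ge2$ and $b\in\Z_p^d$, then for all $j\ge1$,
$$
g^j(x)\equiv x+p^n(I+a+\dots+a^{j-1})\,b \pmod{p^{2n}}.
$$
\end{lem}

\begin{proof}
The series $\sigma(x_i)-x_i$ lie in $(p,x_1,\dots,x_d)^2$, so their partial derivatives lie in $(p,x_1,\dots,x_d)$. This gives (i). As $g$ has coefficients in $\Z_p$, Taylor's formula shows that
$$
g(x+p^nt)\equiv x+p^n(b+at)\pmod{p^{2n}}\qquad (t\in\Z_p^d).
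$$
Starting from $t=0$ and iterating, we get (ii).
\end{proof}

The next proposition says that a cycle which grows keeps growing at all higher levels.

\begin{prop}\label{prop-grow}
Let $\sigma\in G(\cO)$ and $x\in\mathbb{B}$, and suppose that $g(x)=x+p^nb$ with $n\ge2$ and $b\in\Z_p^d$. Then for all $j\ge0$ and $e\ge1$,
$$
g^{ep^j}(x)\equiv x+e\,p^{n+j}b\pmod{p^{n+j+1}}.
$$
\end{prop}

\begin{proof}
Write $a=I+pc$. Since $p$ is odd,
$$
I+a+\dots+a^{p-1}\equiv pI+p\,\frac{p(p-1)}2\,c\equiv pI\pmod{p^2}.
$$
As $2n\ge n+2$, Lemma \ref{lem-lin} yields $g^p(x)=x+p^{n+1}b'$ with $b'\equiv b\pmod p$. Now $\sigma^p$ also lies in $G(\cO)$, so induction on $j$ proves the case $e=1$. The general case follows by applying Lemma \ref{lem-lin} to $\sigma^{p^j}$, because a sum of $e$ matrices congruent to $I$ is congruent to $eI$ modulo $p$.
\end{proof}

\begin{cor}\label{cor-tf}
The group $G(\cO)$ is torsion-free.
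\end{cor}

\begin{proof}
Let $\sigma\in G(\cO)$ with $\sigma\ne1$. A nonzero power series over $\Z_p$ does not vanish identically on $\mathbb{B}$, so $g(x)\ne x$ for some $x\in\mathbb{B}$. By Lemma \ref{lem-lin} (i), $g(x)=x+p^nb$ with $n\ge2$ and $b\not\equiv0\pmod p$. Every positive integer has the form $ep^j$ with $p\nmid e$, and Proposition \ref{prop-grow} gives $g^{ep^j}(x)\neq x$.
\end{proof}

\section{Induced dynamics on $\cO/\m^2$ (characteristic $p$)}\label{sec-p}

Now let $p$ be any prime and $q$ a power of $p$. If the completion of $\cO$ is $\F_q[[x_1,\dots,x_d]]$ with $d\ge1$, then $\cO/\m^2$ is isomorphic to
$$
T'_q:=\F_q[[x_1,\dots,x_d]]/(x_1,\dots,x_d)^2 .
$$
An automorphism of $T'_q$ preserves the subfield $\F_q=\{y: y^q=y\}$ and acts semilinearly on the maximal ideal. Therefore
\begin{equation}\label{eq-autp}
|\Aut(T'_q)|\le(\log_pq)\,q^{d^2}\le q^{d^2+d}.
\end{equation}

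Proposition \ref{prop-grow} has no counterpart here. For example, $x\mapsto x/(1+x)$ has trivial linearization and order $p$. What survives is contained in two propositions, which we state before proving them. They also apply to the rings of Section \ref{sec-zero}.

\begin{prop}\label{prop-resp}
Let $\cO$ be a noetherian local ring whose residue field is finite of characteristic $p$. Then $G(\cO)$ is residually-$p$.
\end{prop}

\begin{prop}\label{prop-bounded}
Let $N$ be a periodic residually-$p$ group whose finite $p$-subgroups have order at most $M$. Then $|N|\le M$.
\end{prop}

The second one rests on the solution of the restricted Burnside problem.

\begin{thm}[Zelmanov \cite{Z1,Z2}]\label{thm-zel}
For given $m$ and $j$, the finite groups with $m$ generators and of exponent dividing $p^j$ have bounded order. Consequently, a finitely generated residually-$p$ group of finite exponent is finite.
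\end{thm}

\begin{proof}[Proof of Proposition \ref{prop-resp}]
For $j\ge2$ let $G_j$ be the group of automorphisms acting trivially on the finite ring $\cO/\m^j$. These are normal subgroups of finite index in $G_2=G(\cO)$. Their intersection is trivial by Krull's theorem.

Let $\sigma\in G_j$, and consider the additive map $\delta:=\sigma-1$. We have $\delta(\cO)\subset\m^j$. Expanding a product of $i$ elements of $\m$ shows that $\delta(\m^i)\subset\m^{i+j-1}$ for $i\geq1$. So $\delta^l(\cO)\subset\m^{2j-1}\subset\m^{j+1}$ for all $l\ge2$. Also $p\,\delta(\cO)\subset\m^{j+1}$, because $p\in\m$. Hence $\sigma^p=(1+\delta)^p$ lies in $G_{j+1}$. It follows that each $G_2/G_j$ is a finite $p$-group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bounded}]
An element of order prime to $p$ has trivial image in every finite $p$-group, so it is trivial. Thus the order of each element of $N$ is a power of $p$, and it is at most $M$. By Theorem \ref{thm-zel}, every finitely generated subgroup of $N$ is a finite $p$-group, and so has at most $M$ elements. Hence $N$ cannot contain $M+1$ distinct elements.
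\end{proof}

\section{Framed points and growth}\label{sec-growth}

Let $\Gamma\subset\Aut_k(k(X))$ be generated by a finite set $S=S^{-1}$.

We first pass to a finitely generated field. Choose generators $t_1,\dots,t_n$ of $k(X)$ over $k$, and write each $s(t_i)$, for $s\in S$, as a quotient of two polynomials in $t_1,\dots,t_n$. Let $k_0\subset k$ be the field generated by the coefficients of these polynomials. Then $F:=k_0(t_1,\dots,t_n)$ is stable under $\Gamma$. The action on $F$ is faithful, since $F$ and $k$ generate $k(X)$. Let $d$ be the transcendence degree of $F$ over its prime field. After adjoining to $F$ an indeterminate fixed by $\Gamma$ if necessary, we may assume that $d\ge1$.

Let $A\subset F$ be a finitely generated subring with fraction field $F$. Prime fields are perfect. So after inverting one element, we may assume that $A$ is smooth of relative dimension $d$ over $\Z$ (in characteristic $0$) or over $\F_p$ (in characteristic $p$).

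Call $q$ \emph{admissible} if it is an odd prime (in characteristic $0$) or a power of $p$ (in characteristic $p$). For admissible $q$, let $M_q$ be the set of maximal ideals $\m$ of $A$ with $|A/\m|=q$. By smoothness, the completion of $A_\m$ is $\Z_q[[x_1,\dots,x_d]]$ in the first case and $\F_q[[x_1,\dots,x_d]]$ in the second. We write $T$ for the corresponding ring $T_q$ or $T'_q$.

\begin{lem}\label{lem-regular}
There is a nonzero $h\in A$ with the following property. If $s\in S$, $\m\in M_q$ and $h\notin\m$, then $s(A_\m)=A_{\m'}$ for some $\m'\in M_q$.
\end{lem}

\begin{proof}
It is enough to treat a single $s$ and then multiply the resulting elements. Put $A':=s^{-1}(A)$. The rings $A$ and $A'$ are finitely generated and have the same fraction field. So there are nonzero $u\in A$ and $u'\in A'$ with $A'\subset A[1/u]$ and $A\subset A'[1/u']$. Write $u'=w/u^j$ with $w\in A$, and put $h:=uw$.

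Suppose that $h\notin\m$. Then $A'\subset A_\m$, and $u'$ is a unit of $A_\m$. Let $\n:=A'\cap\m A_\m$. We have $A'_\n\subset A_\m$ and $A\subset A'[1/u']\subset A'_\n$. An element of $A\setminus\m$ is not in $\n A'_\n\subset\m A_\m$, so it is a unit of $A'_\n$. Hence $A_\m=A'_\n$, and $s(A_\m)=A_{\m'}$ with $\m':=s(\n)$. The residue field of $A_{\m'}$ has $q$ elements. It is the fraction field of the finite domain $A/\m'$, so it equals $A/\m'$. Thus $\m'\in M_q$.
\end{proof}

We use the Lang--Weil estimates \cite{LW} in their uniform form \cite[Theorem 7.7.1]{PoonenBook}. Given a morphism of schemes of finite type over $\Z$, an $e$-dimensional fiber over an $\F_q$-point has $O(q^e)$ rational points. It has $q^e+O(q^{e-1/2})$ rational points if it is geometrically irreducible. The implied constants depend only on the morphism.

\begin{lem}\label{lem-count}
There is a constant $c\ge1$ such that for every real $y\ge1$ there is an admissible $q\in[y,cy]$ with
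$$
0<|M_q|\le cq^d\qquad\text{and}\qquad |\{\m\in M_q: h\in\m\}|\le\frac cq\,|M_q| .
$$
\end{lem}

\begin{proof}
It suffices to consider large $y$. There are $O(q^d)$ homomorphisms $A\to\F_q$, which gives the upper bound for $|M_q|$. The fibers of $\Spec(A/hA)$ over $\Spec\Z$ have dimension at most $d-1$, apart from finitely many fibers in characteristic $0$. So for large admissible $q$, only $O(q^{d-1})$ of these homomorphisms vanish on $h$.

Let $K$ be the algebraic closure of the prime field in $F$. It is a number field or a finite field. Let $R$ be its ring of integers in the first case, and let $R=K$ in the second. Since $A$ is normal, it contains $R$. The generic fiber of $\Spec A\to\Spec R$ is geometrically irreducible of dimension $d$, because $K$ is algebraically closed in $F$. The same is then true of all but finitely many fibers.

{\em Characteristic $0$.} By the prime ideal theorem, for large $y$ the interval $[y,2y]$ contains the norm $q$ of a prime of $R$ of degree one. Then $q$ is an odd prime, and there are at least $q^d/2$ homomorphisms $A\to\F_q$. They correspond bijectively to the elements of $M_q$.

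{\em Characteristic $p$.} Take a power $q$ of $|K|$ in $[y,|K|y]$. For large $y$ there are again at least $q^d/2$ homomorphisms $A\to\F_q$. Only $O(q^{d/2})$ of them land in a proper subfield, so at least $q^d/4$ are surjective. Each element of $M_q$ is the kernel of exactly $\log_pq$ surjections.

In both cases $M_q$ is nonempty, and the proportion of its elements that contain $h$ is $O(1/q)$.
\end{proof}

Fix an admissible $q$. A \emph{framed point} is a pair $v=(\cO,\iota)$, where $\cO$ is a local subring of $F$ and $\iota:\cO\to T$ is a surjective homomorphism whose kernel is the square of the maximal ideal. The group $\Gamma$ acts on the set of all framed points by
$$
\gamma\cdot(\cO,\iota):=(\gamma(\cO),\ \iota\circ\gamma^{-1}).
$$
This action is defined everywhere. Indeterminacy appears only through the fact that $\Gamma$ need not preserve the finite subset
$$
V_q:=\{(\cO,\iota):\ \cO=A_\m\ \text{ for some }\m\in M_q\}.
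$$

\begin{prop}\label{prop-frames}
Let $q$ be given by Lemma \ref{lem-count}, and let $p$ be the prime dividing $q$.\\
\indent {\rm 1)} We have $0<|V_q|\le cq^{D}$, where $D:=d^2+2d$.\\
\indent {\rm 2)} For $\gamma\in B(r)$ we have $|\gamma V_q\setminus V_q|\le\dfrac{cr}{q}\,|V_q|$.\\
\indent {\rm 3)} The stabilizer $\Gamma_v$ of each $v\in V_q$ is residually-$p$. In characteristic $0$ it is torsion-free.
\end{prop}

\begin{proof}
Distinct ideals $\m$ give distinct rings $A_\m$, and each of these rings carries exactly $|\Aut(T)|$ maps $\iota$. So 1) follows from \eqref{eq-aut0}, \eqref{eq-autp} and Lemma \ref{lem-count}.

By Lemma \ref{lem-regular}, a generator $s$ sends $(A_\m,\iota)$ into $V_q$ unless $h\in\m$. Hence $|sV_q\setminus V_q|\le(c/q)|V_q|$. Assertion 2) follows by induction on $r$, using
$$
|\gamma\gamma'V_q\setminus V_q|\le|\gamma\gamma'V_q\setminus\gamma V_q|+|\gamma V_q\setminus V_q|
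=|\gamma'V_q\setminus V_q|+|\gamma V_q\setminus V_q| .
$$

An element of $\Gamma$ fixing $(A_\m,\iota)$ preserves $A_\m$ and acts trivially on its quotient by the square of the maximal ideal. It is determined by its restriction to $A_\m$, whose fraction field is $F$. So $\Gamma_v$ embeds in $G(A_\m)$, and 3) follows from Proposition \ref{prop-resp} and Corollary \ref{cor-tf}.
\end{proof}

\begin{thm}\label{thm-growth}
There is a constant $C$ such that for every integer $r\ge1$ there are a prime $p$, a residually-$p$ subgroup $N\subset\Gamma$ and an element $\gamma\in\Gamma$ with
$$
|B(r)|\le Cr^D\,|B(r)\cap\gamma N| .
$$
In characteristic $0$ the group $N$ is torsion-free. In positive characteristic, $p$ is the characteristic.
\end{thm}

\begin{proof}
Apply Lemma \ref{lem-count} with $y=2cr$, so that $2cr\le q\le2c^2r$, and write $V=V_q$. By Proposition \ref{prop-frames} 2), each element of $B(r)$ sends at least half of the points of $V$ into $V$. Therefore
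$$
|\{(\gamma,v)\in B(r)\times V:\ \gamma v\in V\}|\ \ge\ \tfrac12\,|B(r)|\,|V| .
$$
So some $v\in V$ is sent into $V$ by at least $|B(r)|/2$ elements of $B(r)$. Among these elements, at least $|B(r)|/(2|V|)$ send $v$ to one and the same point. They lie in a single left coset of $N:=\Gamma_v$. By Proposition \ref{prop-frames} 1) we have $2|V|\le 2c(2c^2r)^D$, so we may take $C=2c(2c^2)^D$. The properties of $N$ are those of Proposition \ref{prop-frames} 3).
\end{proof}

\section{Finiteness of periodic groups}\label{sec-finite}

We recall the theorem which turns a bound on balls into algebraic information.

\begin{thm}[Gromov \cite{Gromov}]\label{thm-gromov}
Let $\Gamma$ be a finitely generated group. If there are constants $C$ and $D$ with $|B(r)|\le Cr^D$ for all $r\geq1$, then $\Gamma$ has a nilpotent subgroup of finite index.
\end{thm}

A subgroup of finite index in a finitely generated group is finitely generated, and a finitely generated periodic nilpotent group is finite. So a periodic group satisfying the hypothesis of Theorem \ref{thm-gromov} is finite.

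\begin{thm}\label{thm-zero}
Let $X$ be a variety over a field of characteristic $0$, and let $\Gamma\subset\Bir(X)$ be finitely generated and periodic. Then $\Gamma$ is finite.
\end{thm}

\begin{proof}
For each $r$, the subgroup $N$ of Theorem \ref{thm-growth} is both torsion-free and periodic. It is therefore trivial, and $|B(r)|\le Cr^D$. We conclude by Theorem \ref{thm-gromov}.
\end{proof}

\begin{thm}\label{thm-p}
Let $X$ be a variety over a field of characteristic $p>0$, and let $\Gamma\subset\Bir(X)$ be finitely generated and periodic. Then $\Gamma$ is finite if and only if its finite $p$-subgroups have bounded order.
\end{thm}

\begin{proof}
The condition is clearly necessary. Suppose that the finite $p$-subgroups have order at most $M$. By Proposition \ref{prop-bounded}, the subgroup $N$ of Theorem \ref{thm-growth} has at most $M$ elements. Hence $|B(r)|\le CMr^D$ for all $r$, and Theorem \ref{thm-gromov} applies.
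\end{proof}

\begin{thm}\label{thm-amenable}
Let $X$ be a variety over any field. Every non-amenable subgroup $\Gamma\subset\Bir(X)$ contains a finitely generated non-amenable subgroup which is residually-$p$ for some prime $p$. Every subgroup of $\Bir(X)$ of finite exponent is amenable.
\end{thm}

\begin{proof}
A group is amenable if all its finitely generated subgroups are. So we may assume that $\Gamma$ is finitely generated, and it suffices to find a non-amenable residually-$p$ subgroup.

Let $q$ run through an unbounded sequence given by Lemma \ref{lem-count}, and let $\Omega$ be the disjoint union of the sets $\Gamma V_q$. Let $\xi_q\in\ell^2(\Omega)$ be the indicator function of $V_q$, normalized to have norm one. By Proposition \ref{prop-frames} 2), we have $\|s\xi_q-\xi_q\|^2\le2c/q$ for $s\in S$. So the trivial representation of $\Gamma$ is weakly contained in $\ell^2(\Omega)$. The latter is a direct sum of representations $\ell^2(\Gamma/\Gamma_v)$ with $v\in V_q$.

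We now use two standard facts \cite[Appendices F and G]{BHV}. A group is amenable if and only if its trivial representation is weakly contained in its regular representation, and induction preserves weak containment. If all the $\Gamma_v$ were amenable, then $\ell^2(\Omega)$ would be weakly contained in $\ell^2(\Gamma)$, and $\Gamma$ would be amenable. So some $\Gamma_v$ is non-amenable, and it is residually-$p$ by Proposition \ref{prop-frames} 3).

The last assertion follows from the first and from Theorem \ref{thm-zel}.
\end{proof}

\section{Periodic subgroups of Cremona groups}\label{sec-cremona}

In this section the characteristic is $0$, and periodic subgroups are no longer assumed to be finitely generated. We state the two results first and give their proofs afterwards.

\begin{thm}\label{thm-cremona}
For each $n$ there is a constant $J=J(n)$ with the following property. Let $X$ be a rationally connected variety of dimension $n$ over an algebraically closed field of characteristic $0$, and let $G\subset\Bir(X)$ be periodic. Then $G$ has a subgroup of index at most $J$ which embeds in $(\Q/\Z)^n$. Consequently:\\
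\indent {\rm 1)} $G$ is countable and embeds in $\GL_{nJ}(\mathbb{C})$;\\
\indent {\rm 2)} if $G$ has finite exponent $e$, then $|G|\le Je^n$.
\end{thm}

Theorem E follows because $\Cr_n(k)\subset\Cr_n(\overline{k})$. The group $(\Q/\Z)^n$ itself occurs in $\Cr_n(\mathbb{C})$, as the torsion subgroup of the diagonal torus.

\begin{thm}\label{thm-fg}
Let $X$ be a geometrically irreducible variety over a field that is finitely generated over $\Q$. Then every periodic subgroup of $\Bir(X)$ is finite.
\end{thm}

We need the following facts about finite groups. Prokhorov and Shramov proved them assuming the boundedness of terminal Fano varieties, which was later established by Birkar.

\begin{thm}[{\cite[Theorem 4.2]{PS16}, \cite[Theorem 1.4]{PS14}, \cite{Birkar}}]\label{thm-ps}
\ \\
\indent {\rm (i)} For each $n$ there is a constant $J_0(n)$ such that a finite group of automorphisms of an $n$-dimensional rationally connected projective variety, over an algebraically closed field of characteristic $0$, has a subgroup of index at most $J_0(n)$ with a fixed point.\\
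\indent {\rm (ii)} If $X$ is as in Theorem \ref{thm-fg}, then the finite subgroups of $\Bir(X)$ have bounded order.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm-cremona}]
Let $H\subset G$ be a finite subgroup. By equivariant resolution of singularities, $H$ acts faithfully by automorphisms on a smooth projective variety birational to $X$. By Theorem \ref{thm-ps} (i), a subgroup of index at most $J_0(n)$ fixes a point. In characteristic $0$ this subgroup acts faithfully on the tangent space at that point. By Jordan's theorem for $\GL_n$, it has an abelian subgroup whose index is bounded in terms of $n$, and this abelian subgroup is diagonalizable. So there is $J=J(n)$ such that the set
$$
\mathcal{A}(H):=\{L\subset H \text{ a subgroup}:\ [H:L]\le J,\ L\text{ embeds in }(\Q/\Z)^n\}
$$
is nonempty.

By Theorem \ref{thm-zero}, $G$ is the directed union of its finite subgroups. For $H\subset H'$, intersection with $H$ maps $\mathcal{A}(H')$ to $\mathcal{A}(H)$. An inverse limit of nonempty finite sets is nonempty, so we can choose $L_H\in\mathcal{A}(H)$ compatibly for all $H$. The union $L$ of the $L_H$ is an abelian subgroup of $G$. Any $J+1$ elements of $G$ lie in some $H$, and two of them then lie in the same coset of $L_H$. Hence $[G:L]\le J$.

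For each prime $\ell$, the elements of $L$ killed by $\ell$ form an $\F_\ell$-vector space of dimension at most $n$. So the subgroup $L_0$ generated by the elements of prime order embeds in $(\Q/\Z)^n$. As $(\Q/\Z)^n$ is divisible, this embedding extends to a homomorphism on $L$. The extension is injective, because every nontrivial subgroup of $L$ meets $L_0$ nontrivially.

Assertion 1) follows by inducing a faithful $n$-dimensional complex representation from $L$ to $G$. Assertion 2) holds because exactly $e^n$ elements of $(\Q/\Z)^n$ are killed by $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fg}]
Let $M$ be the bound of Theorem \ref{thm-ps} (ii). By Theorem \ref{thm-zero}, any finite subset of a periodic subgroup $G$ generates a finite group, which has at most $M$ elements. Hence $|G|\le M$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adian} S. I. Adian, \emph{The Burnside problem and identities in groups}, Springer, 1979.

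\bibitem{BL} H. Bass and A. Lubotzky, Automorphisms of groups and of schemes of finite type, \emph{Israel J. Math.} 44 (1983), 1--22.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.

\bibitem{Bell} J. P. Bell, A generalised Skolem--Mahler--Lech theorem for affine varieties, \emph{J. London Math. Soc.} 73 (2006), 367--379.

\bibitem{BGT} J. P. Bell, D. Ghioca and T. J. Tucker, Applications of $p$-adic analysis for bounding periods of subvarieties under \'etale maps, \emph{Int. Math. Res. Not.} (2015), 3576--3597.

\bibitem{Birkar} C. Birkar, Singularities of linear systems and boundedness of Fano varieties, \emph{Ann. of Math.} 193 (2021), 347--405.

\bibitem{Cantat} S. Cantat, Sur les groupes de transformations birationnelles des surfaces, \emph{Ann. of Math.} 174 (2011), 299--340.

\bibitem{CantatSurvey} S. Cantat, The Cremona group, in \emph{Algebraic geometry: Salt Lake City 2015}, Proc. Sympos. Pure Math. 97.1, Amer. Math. Soc., 2018, 101--142.

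\bibitem{CX} S. Cantat and J. Xie, Algebraic actions of discrete groups: the $p$-adic method, \emph{Acta Math.} 220 (2018), 239--295.

\bibitem{Cornulier} Y. Cornulier, Sofic profile and computability of Cremona groups, \emph{Michigan Math. J.} 62 (2013), 823--841.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, Isop\'erim\'etrie pour les groupes et les vari\'et\'es, \emph{Rev. Mat. Iberoamericana} 9 (1993), 293--314.

\bibitem{DZ} D. L. Desjardins and M. E. Zieve, Polynomial mappings mod $p^n$, arXiv:math/0103046.

\bibitem{FL} A. Fan and L. Liao, On minimal decomposition of $p$-adic polynomial dynamical systems, \emph{Adv. Math.} 228 (2011), 2116--2144.

\bibitem{Gromov} M. Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} 53 (1981), 53--73.

\bibitem{Harpe} P. de la Harpe, \emph{Topics in geometric group theory}, Univ. of Chicago Press, 2000.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.

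\bibitem{LPU} A. Lonjou, P. Przytycki and C. Urech, Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded, \emph{J. \'Ec. polytech. Math.} 11 (2024).

\bibitem{Poonen} B. Poonen, $p$-adic interpolation of iterates, \emph{Bull. London Math. Soc.} 46 (2014), 525--527.

\bibitem{PoonenBook} B. Poonen, \emph{Rational points on varieties}, Grad. Stud. Math. 186, Amer. Math. Soc., 2017.

\bibitem{PS14} Yu. Prokhorov and C. Shramov, Jordan property for groups of birational selfmaps, \emph{Compos. Math.} 150 (2014), 2054--2072.

\bibitem{PS16} Yu. Prokhorov and C. Shramov, Jordan property for Cremona groups, \emph{Amer. J. Math.} 138 (2016), 403--418.

\bibitem{Urech} C. Urech, Subgroups of elliptic elements of the Cremona group, \emph{J. Reine Angew. Math.} 770 (2021), 27--57.

\bibitem{Z1} E. I. Zelmanov, Solution of the restricted Burnside problem for groups of odd exponent, \emph{Math. USSR-Izv.} 36 (1991), 41--60.

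\bibitem{Z2} E. I. Zelmanov, Solution of the restricted Burnside problem for $2$-groups, \emph{Math. USSR-Sb.} 72 (1992), 543--565.

\end{thebibliography}

\end{document}
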